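\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{dfn*}{Definition}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Uniqueness of Ricci Flow from Singular Spaces and Diffeomorphism Stability via (contracting) Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Perelman's Stability Theorem states that Gromov--Hausdorff close, noncollapsed manifolds with a lower sectional curvature bound are homeomorphic. We show that they are diffeomorphic, in every dimension, if the lower bound is on the curvature operator or on the complex sectional curvature. This follows from a uniqueness theorem: a Ricci flow with sectional curvature bounded below and with bounded geometry at scale $\sqrt t$ is determined by the metric space from which it emerges, with no restriction on the singularities of that space. As in the heat flow approach of Kim and Milman to Caffarelli's theorem, we let a diffusion produce a contraction from one flow to the other. In non-negative curvature, preservation of convexity along the heat semigroup forces this contraction to be an isometry. The general case follows by a blow-up argument and an integral estimate. As further applications, isometries of the singular space are smooth, and such flows out of cones are self-similar.
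\end{abstract}

\section{Introduction}

This paper concerns the smooth counterpart of the following Stability Theorem of G.~Perelman \cite{Per} (see \cite{Kap} for a detailed proof):

\begin{thm*}[Perelman]
For all $n$ and $v,D>0$ there is $\delta>0$ with the following property. If two closed Riemannian $n$-manifolds have sectional curvature at least $-1$, volume at least $v$ and diameter at most $D$, and their Gromov--Hausdorff distance is less than $\delta$, then they are homeomorphic.
\end{thm*}

The Diffeomorphism Stability Question asks whether they must be diffeomorphic (see \cite{GW,PW1}). Pro and Wilhelm answered it in dimension four \cite{PW2}, and in higher dimensions under restrictions on the singularities of the limit space \cite{PW1}.

We will work with a stronger curvature hypothesis. A manifold has \emph{complex sectional curvature at least $-1$} if $\Rm(z\wedge w,\bar z\wedge\bar w)\geq-|z\wedge w|^2$ for all complexified tangent vectors $z,w$. This holds if the curvature operator is at least $-1$, and it implies $\sec\geq-1$. Bamler, Cabezas-Rivas and Wilking \cite{BCW} showed that the Ricci flow smooths noncollapsed manifolds of this kind for a uniform time, and hence also smooths their Gromov--Hausdorff limits. However, the flow on the limit is obtained along a subsequence. Two subsequences could a priori give different flows, living on different smooth manifolds. We prove that this does not happen.

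\subsection{Main Result}

Fix $n\geq2$, $K\geq1$ and $\kappa\geq0$.

\begin{dfn*}
A \emph{$(K,\kappa)$-flow} is a solution $(M,g(t))_{t\in(0,T]}$ of $\partial_tg=-2\Ric$ by complete metrics on a connected $n$-manifold, such that:
\begin{equation}\label{eq:class}
|\Rm|\leq K/t~,\qquad \inj\geq\sqrt{t/K}~,\qquad \sec\geq-\kappa~.
\end{equation}
\end{dfn*}

Write $d_t$, or $d^g_t$, for the distance of $g(t)$. The distance estimates of Hamilton and Perelman (see \cite[Lemma 3.1]{ST2}) give $C=C(n,K)$ such that for $s\leq t$:
\begin{equation}\label{eq:dist}
d_s-C(\sqrt t-\sqrt s)\;\leq\; d_t\;\leq\; e^{(n-1)\kappa(t-s)}d_s~.
\end{equation}
Hence $d_0:=\lim_{s\to0}d_s$ exists, and (\ref{eq:dist}) holds for $s=0$ too. It follows that $d_0$ is a proper metric inducing the topology of $M$. We call $(M,d_0)$ the \emph{initial space} of the flow.

\begin{thm}\label{thm:unique}
Let $(M,g(t))$ and $(N,h(t))$ be $(K,\kappa)$-flows on $(0,T]$, and let $\iota:(M,d_0^g)\to(N,d_0^h)$ be an isometry of their initial spaces. Then $\iota$ is a smooth diffeomorphism, and $\iota^*h(t)=g(t)$ for all $t\in(0,T]$.
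\end{thm}

\begin{thm}\label{thm:stable}
For all $n$ and $v,D,\eps>0$ there is $\delta>0$ with the following property. If two closed connected Riemannian $n$-manifolds have complex sectional curvature at least $-1$, volume at least $v$ and diameter at most $D$, and their Gromov--Hausdorff distance is less than $\delta$, then there is a diffeomorphism between them which changes all distances by at most $\eps$.
\end{thm}

\begin{rmk*}
For closed $M$, the injectivity radius bound in (\ref{eq:class}) follows from the other two bounds after enlarging $K$. Indeed, as $t\to0$ the diameter stays bounded above and the volume stays bounded below, so the Bishop--Gromov inequality and \cite{CGT} apply.
\end{rmk*}

Earlier uniqueness results treat the following situations:
\begin{itemize}
\item Smooth initial metrics of bounded curvature (Hamilton; Chen and Zhu \cite{CZ}).
\item Closed Alexandrov surfaces (Richard \cite{Ric}).
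\item Expanding solitons of positive curvature operator which come out of cones over smooth links (Deruelle \cite{Der}).
\item Initial spaces which are nearly Euclidean at small scales. Stability estimates in this setting are due to Deruelle, Schulze and Simon \cite{DSS}. The work closest to ours is that of Flower \cite{Flo}, who proved uniqueness, smoothness of isometries and diffeomorphism stability for those limits of the above manifolds which are \emph{Reifenberg}.
\end{itemize}
The Reifenberg condition excludes even a single cone point. Theorems \ref{thm:unique} and \ref{thm:stable} make no assumption on the singularities. Some curvature condition is needed in Theorem \ref{thm:unique}, since Angenent and Knopf \cite{AK} found cones admitting several expanding solitons.

\subsection{The Construction}

Our approach resembles the proof by Kim and Milman \cite{KM} of Caffarelli's Contraction Theorem. They evolve a measure by a diffusion and take as their map the flow of the resulting advection field. The map is then a contraction by virtue of a matrix inequality, namely log-concavity, which is propagated by the parabolic maximum principle. No smallness enters this argument. That is the feature we need, since near a singular point two flows are not known to be close at scale $\sqrt t$.

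We work with metrics in place of measures. Given a change of time $\phi$, consider the harmonic map heat flow:
\begin{equation}\label{eq:HM}
\partial_tF=\operatorname{tr}\nabla dF~,\qquad F_t:(M,g(t))\to(N,h(\phi(t)))~.
\end{equation}
Suppose for a moment that $\phi(t)=t$ and that the $F_t$ are diffeomorphisms. Then $\bar g(t):=(F_t)_*g(t)$ solves a diffusion equation on $N$, the Ricci--DeTurck flow, and $F_t$ is the flow of its advection field:
\[
\partial_tF_t=W_t\circ F_t~,\qquad W_t:=\bar g^{ij}\big(\Gamma(h)-\Gamma(\bar g)\big)_{ij}~.
\]
The map $F_t$ is a contraction precisely when $\bar g(t)\geq h(t)$, and this is the matrix inequality we propagate. As we do not know beforehand that $F_t$ is invertible, we work with (\ref{eq:HM}) directly. Negative curvature is compensated by running the clock of the target slightly faster.

\begin{thm}\label{thm:contract}
In the setting of Theorem \ref{thm:unique}, assume $\kappa T\leq1/(4n^2)$, and put $a:=4(n-1)\kappa$ and $\phi(t):=\int_0^te^{a\tau}d\tau$. Then (\ref{eq:HM}) has a smooth solution on $(0,T/4]$ such that, with $C=C(n,K)$:
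\[
F_t^*h(\phi(t))\leq e^{at}g(t)~,\qquad \sup_{x\in M} d^h_t(F_t(x),\iota(x))\leq C\sqrt t~.
\]
\end{thm}

Lee and Tam \cite{LT} and Lee and Wan \cite{LW} have used (\ref{eq:HM}), coupled with Ricci flow, to propagate contractions in proving rigidity theorems. Our computation in Subsection \ref{sub:preserve} is of the same kind. What is needed here in addition is to start from two singular metrics, and to allow negative curvature.

\subsection{The Reduction}

If $\kappa=0$ and $M$ is closed, we are nearly done. Theorem \ref{thm:contract} gives surjective contractions in both directions, so the volumes agree and the contractions are isometries. But blowing up a flow with $\kappa>0$ produces noncompact manifolds, where a surjective contraction at bounded distance from the identity may lose volume. We exclude this by showing that $F_t$ can only move points outwards, as measured by a convex solution of the heat equation.

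\begin{thm}\label{thm:rigid}
In the setting of Theorem \ref{thm:unique}, assume $\kappa=0$.
\begin{enumerate}
\item There are solutions $\Psi^g$ and $\Psi^h$ of the heat equation along the two flows which, at every time, are convex and $1$-Lipschitz, have compact sublevel sets, and satisfy $|\Psi_t^g-\Psi_t^h\circ\iota|\leq C\sqrt t$.
\item Let $F$ solve (\ref{eq:HM}) on $(0,T/4]$ with $\phi(t)=t$. If $F_t^*h(t)\leq g(t)$ and $d^h_t(F_t,\iota)\leq A\sqrt t$ for some constant $A$, then $F_t=\iota$ and $\iota^*h(t)=g(t)$ on $(0,T/4]$.
\end{enumerate}
\end{thm}

When $\kappa>0$, Theorem \ref{thm:rigid} and a blow-up argument show that $F_t$ is almost isometric for small $t$. Only then do we use a perturbative estimate, which turns ``almost'' into ``exactly''.

\subsection{Applications}

Besides Theorem \ref{thm:stable}, we deduce that the smoothing of \cite{BCW} is canonical and depends continuously on the limit space. We also show that it retains all symmetries of that space. Applied to dilations, this shows that a $(K,0)$-flow out of a metric cone is self-similar, however singular the link may be.

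\subsection{Afterthoughts}

Theorem \ref{thm:unique} uses only sectional curvature. Complex sectional curvature enters Theorem \ref{thm:stable} solely through the existence theorem of \cite{BCW}. We do \emph{not} settle the Diffeomorphism Stability Question under a lower bound on sectional curvature alone, where that theorem is unavailable.

\subsection{Organization}

Sections \ref{sec:contract} and \ref{sec:rigid} contain the proofs of Theorems \ref{thm:contract} and \ref{thm:rigid}. We complete the proof of Theorem \ref{thm:unique} in Section \ref{sec:sign}. Theorem \ref{thm:stable} and the other applications are derived in Section \ref{sec:apps}.

\section{Proof of Theorem \ref{thm:contract}}\label{sec:contract}

Until the end of Section \ref{sec:sign} we assume $\kappa T\leq1/(4n^2)$. Constants $C,c,C_m>0$ depend only on $n,K$ (and $m$), and may change between occurrences. For $s\leq t$ we have
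\begin{equation}\label{eq:metric}
(s/t)^Cg(s)\leq g(t)\leq e^{2(n-1)\kappa(t-s)}g(s)~.
\end{equation}
Shi's estimates \cite{Shi} give $|\nabla^m\Rm|\leq C_mt^{-1-m/2}$, so $g(t)$ has uniformly bounded geometry at scale $\sqrt t$. For a symmetric $2$-tensor $\alpha$ we write
\[
D_t\alpha:=\partial_t\alpha+\alpha(\Ric\,\cdot,\cdot)+\alpha(\cdot,\Ric\,\cdot)~,
\]
so that $D_tg=0$. We use three groups of standard facts, always on time intervals $[s,t]$ with $s>0$.

\medskip\noindent\textbf{The maximum principle.}
Let $w$ be bounded and continuous, with $(\partial_\tau-\Delta)w\leq A(\tau)w$ in the barrier sense wherever $w>0$. Then $\sup w_+(t)\leq e^{\int_s^tA}\sup w_+(s)$. If $\lambda$ is the largest eigenvalue of $\alpha$, with unit eigenvector $e$, then $(\partial_t-\Delta)\lambda\leq\big((D_t-\Delta)\alpha\big)(e,e)$ in the barrier sense.

\medskip\noindent\textbf{The heat equation.}
Let $P_{s,t}$ be the solution operator of $\partial_tu=\Delta_{g(t)}u$. It acts by integration against probability measures. For a solution $u$, the Hessian $H=\nabla^2u$ satisfies
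\begin{equation}\label{eq:Lich}
(D_t-\Delta)H_{ij}=2R_{ikjl}H_{kl}~,
\end{equation}
where $R_{ijij}$ denotes sectional curvature. Also $(\partial_t-\Delta)u^2=-2|\nabla u|^2$ and $(\partial_t-\Delta)|\nabla u|^2=-2|H|^2$. Apply the maximum principle to $|\nabla u|^2$, to $2(t-s)|\nabla u|^2+u^2$ and to $(t-s)|H|^2+C|\nabla u|^2$, and approximate general data by smooth data. This gives:
\begin{gather}
|\nabla P_{s,t}u|\leq\Lip_{d_s}u~,\qquad |\nabla P_{s,t}u|\leq\frac{\sup|u|}{\sqrt{2(t-s)}}~,\label{eq:grad}\\
|\nabla^2P_{s,t}u|\leq\frac{C\Lip_{d_s}u}{\sqrt{t-s}}~,\qquad |P_{s,t}u-u|\leq C\sqrt{t-s}\,\Lip_{d_s}u~.\label{eq:hess}
\end{gather}

\noindent\textbf{The harmonic map heat flow.}
All our changes of time satisfy $t\leq\phi(t)\leq T$ and $1\leq\phi'\leq2$, with $\phi'$ either constant or a multiple of $e^{at}$. In charts of uniform size, (\ref{eq:HM}) is a semilinear uniformly parabolic system, and the usual theory applies (see \cite{ES,CZ,HT}). If $\nabla^mdF_s$ is bounded for every $m\geq0$, there is a short-time solution with the same property. It continues for as long as $|dF|$ stays bounded. While $|dF|^2\leq2n$, Bernstein's method gives
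\begin{equation}\label{eq:Bern}
|\nabla^mdF_t|\leq C_m(t-s)^{-m/2}~.
\end{equation}
If moreover $|\nabla^mdF_s|\leq C_ms^{-m/2}$ for all $m$, one may replace $t-s$ by $t$ in (\ref{eq:Bern}), with new constants. Integrating (\ref{eq:Bern}) for $m=1$ in time and using (\ref{eq:metric}), we get
\begin{equation}\label{eq:move}
d^h_{\phi(t)}(F_t,F_s)\leq C\sqrt{t-s}~.
\end{equation}

\subsection{An initial map}

We first replace $\iota$ by a smooth map which is nearly a contraction. This is possible if the target has been smoothed for much longer than the source.

\begin{lem}\label{lem:start}
Let $\sigma\in(0,T]$, $\eps>0$ and $L:=e^{(n-1)\kappa\sigma}$. For all small enough $s>0$ there is a smooth map $f:(M,g(s))\to(N,h(\sigma))$, with $\nabla^mdf$ bounded for every $m$, such that $\|df\|_{op}\leq L+\eps$ and $d^h_\sigma(f,\iota)\leq\eps$.
\end{lem}

\begin{proof}
We take a center of mass, as in \cite{Kar}, with respect to the heat kernel. Give $N$ the metric $h(\sigma)$, with distance $d$. By (\ref{eq:dist}), $\iota$ is $L$-Lipschitz from $d_0^g$ to $d$.

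Fix a small $\eta>0$. Given $\rho>0$, choose a smooth $\chi$ with $0\leq\chi(r)\leq r$ and $|\chi'|\leq1$, such that $\chi(r)=r$ for $r\leq\rho$ and $\chi(r)=0$ for $r\geq3\rho$. Define
\[
V(z,y):=\chi(|\xi|)\frac{\xi}{|\xi|}\in T_zN~,\qquad \xi=\exp_z^{-1}y~,
\]
with $V=0$ if $d(z,y)\geq3\rho$. By bounded geometry we may fix $\rho$ so small that:
\begin{itemize}
\item balls of radius $\rho$ are strongly convex, and $V$ has bounded derivatives of all orders;
\item $\|d_yV\|_{op}\leq1+\eta$ everywhere;
\item $\|\nabla_zV+\mathrm{Id}\|_{op}\leq\eta$ when $d(z,y)\leq\rho$.
\end{itemize}
For $s<1/2$, let $\nu_x$ be the measure representing $u\mapsto P_{s^2,s}u(x)$ on $M$, and put
\[
Y(z,x):=\int V(z,\iota(y))\,d\nu_x(y)\in T_zN~.
\]

For a unit vector $e\in T_zN$, the function $u=\langle V(z,\iota(\cdot)),e\rangle$ is $L'$-Lipschitz for $d_0^g$, where $L'=(1+\eta)L$. By (\ref{eq:dist}), it is within $Cs$ of the function $\inf_y[u(y)+L'd_{s^2}(\cdot,y)]$, which is $L'$-Lipschitz for $d_{s^2}$. Apply the first estimate in (\ref{eq:grad}) to the latter function and the second to the difference. As $e$ is arbitrary,
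\begin{equation}\label{eq:dxY}
\|d_xY\|_{op}\leq(1+\eta)L+C\sqrt s~.
\end{equation}

Next, (\ref{eq:hess}) applied to $d_{s^2}(x,\cdot)$, together with (\ref{eq:dist}), gives
\[
\int d(\iota(x),\iota(y))\,d\nu_x(y)\leq C\sqrt s~.
\]
Hence $|Y(\iota(x),x)|\leq C\sqrt s$. By Markov's inequality we also have, for small $s$ and uniformly in $x$,
\[
\|\nabla_zY+\mathrm{Id}\|_{op}\leq2\eta\qquad\text{for }z\in B(\iota(x),\rho/2)~.
\]
So along any unit speed geodesic $\gamma$ in this ball, $\langle Y,\gamma'\rangle$ decreases at rate at least $1/2$. Thus $Y(\cdot,x)$ has at most one zero in the ball, and points inwards on a concentric sphere of radius $C\sqrt s$. It therefore has exactly one zero $f(x)$, and $d(f(x),\iota(x))\leq C\sqrt s$.

By the implicit function theorem, $f$ is smooth and $df=-(\nabla_zY)^{-1}d_xY$. The higher derivatives of $f$ are bounded because those of $Y$ are. By (\ref{eq:dxY}), taking first $\eta$ and then $s$ small gives $\|df\|_{op}\leq L+\eps$.
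\end{proof}

\subsection{Contraction is preserved}\label{sub:preserve}

Let $F$ solve (\ref{eq:HM}), and put $\alpha:=F_t^*h(\phi(t))$. At a given point choose orthonormal bases $\{e_i\}$ and $\{\tilde e_i\}$ with $dF(e_i)=\sqrt{\lambda_i}\,\tilde e_i$, where $\lambda_1\geq\dots\geq\lambda_n\geq0$. Let $S_{il}$ be the sectional curvature of the target on the plane $\tilde e_i\wedge\tilde e_l$.

In the Bochner formula for $\alpha$, the Ricci curvature of the source is absorbed by $D_t$. The curvature of the target contributes $2\lambda_i\sum_{l\neq i}S_{il}\lambda_l$, and its motion contributes $-2\phi'\Ric_h(dF(e_i),dF(e_i))$. Hence:
\begin{equation}\label{eq:Bochner}
\big((D_t-\Delta)\alpha\big)(e_i,e_i)=-2|\nabla dF(\cdot,e_i)|^2+2\lambda_i\sum_{l\neq i}S_{il}\,(\lambda_l-\phi')~.
\end{equation}

\begin{lem}\label{lem:preserve}
Suppose that on $[s,t_1]$ the function $\Lambda:=\phi'$ satisfies $\Lambda'=a\Lambda$ and $1\leq\Lambda\leq2$. If $F_s$ has bounded derivatives of all orders and $\alpha\leq\Lambda g$ at time $s$, then the solution exists and satisfies $\alpha\leq\Lambda g$ on $[s,t_1]$.
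\end{lem}

\begin{proof}
Work on a compact subinterval of the interval of existence. There $\lambda_1$ is bounded, and $S_{il}\leq B$ for some $B>0$. Put $w:=\lambda_1-\Lambda$, and consider a point where $w>0$. If $\lambda_l\leq\Lambda$ then $S_{1l}(\lambda_l-\Lambda)\leq\kappa\Lambda$. Otherwise $S_{1l}(\lambda_l-\Lambda)\leq Bw$. Since $\Lambda'\geq2(n-1)\kappa\Lambda^2$, (\ref{eq:Bochner}) gives
\begin{align*}
(\partial_t-\Delta)w&\leq2(n-1)\lambda_1(\kappa\Lambda+Bw)-2(n-1)\kappa\Lambda^2\\
&=2(n-1)(\kappa\Lambda+B\lambda_1)\,w~.
\end{align*}
By the maximum principle $w\leq0$. In particular $|dF|^2\leq2n$, so the solution continues up to $t_1$.
\end{proof}

\subsection{Passing to time zero}

\begin{proof}[Proof of Theorem \ref{thm:contract}]
Take $\sigma_j\to0$ and $\eps_j\to0$. Let $f_j$ be given by Lemma \ref{lem:start} at a time $s_j\leq\sigma_j$, and set
\[
\Lambda_j(t):=\big(e^{(n-1)\kappa\sigma_j}+\eps_j\big)^2e^{a(t-s_j)}~,\qquad\phi_j(t):=\sigma_j+\int_{s_j}^t\Lambda_j~.
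\]
For large $j$ we have $1\leq\Lambda_j\leq2$ and $t\leq\phi_j(t)\leq T$ on $[s_j,T/4]$. Lemma \ref{lem:preserve} yields solutions $F^j$ on this interval, starting from $f_j$, with $(F^j_t)^*h(\phi_j(t))\leq\Lambda_j(t)g(t)$. By (\ref{eq:move}),
\[
d^h_{\phi_j(t)}(F^j_t,\iota)\leq C(\sqrt t+\eps_j)~.
\]
By (\ref{eq:Bern}), a subsequence converges smoothly on compact subsets of $M\times(0,T/4]$. Since $\phi_j\to\phi$ and $t\leq\phi(t)\leq2t$, the limit has the required properties.
\end{proof}

The solution just constructed also satisfies
\begin{equation}\label{eq:Fder}
|\nabla^mdF_t|\leq C_mt^{-m/2}\qquad\text{for all }m\geq0~.
\end{equation}
We record two simple facts for later use.

\begin{lem}\label{lem:onto}
Let $F$ solve (\ref{eq:HM}) on $(0,t_1]$, with $d^h_t(F_t,\iota)\leq A\sqrt t$. Then each $F_t$ is onto. If moreover $\phi(t)=t$ and $F_t^*h(t)=g(t)$ for all $t$, then $F_t=\iota$.
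\end{lem}

\begin{proof}
By (\ref{eq:dist}), $d^h_{t_1}(F_t,\iota)\leq CA\sqrt t$. So setting $F_0:=\iota$ gives a proper homotopy from the homeomorphism $\iota$ to $F_t$. Thus $F_t$ has degree one modulo $2$, and is onto. A local isometry has $\nabla dF=0$. In the second case $F_t$ is therefore independent of $t$, and equals its limit $\iota$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

In this section $\kappa=0$.

\subsection{Convexity along the heat semigroup}

Preservation of convexity by the heat equation along a Ricci flow with $\sec\geq0$ goes back to Ni \cite{Ni}. We include the version we need.

\begin{lem}\label{lem:convex}
If $b$ is convex and $1$-Lipschitz on $(M,g(s))$, then $P_{s,t}b$ is convex on $(M,g(t))$ for all $t\geq s$.
\end{lem}

\begin{proof}
Following Greene and Wu \cite{GrW}, let $b^\eta(x)$ be the average of $b(\exp_x\xi)$ against a smooth radial probability density supported in $\{|\xi|\leq\eta\}$. For small $\eta$, $b^\eta$ is smooth, its derivatives of positive order are bounded, and $|b^\eta-b|\leq\eta$.

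Let $\xi(r)$ be parallel along a unit speed geodesic $\gamma$. The curve $\exp_{\gamma(r)}\xi(r)$ has acceleration at most $B|\xi|$, where $B$ depends only on $n,K,s$. Along this curve $b''\geq-B|\xi|$ in the sense of distributions. Averaging gives $\nabla^2b^\eta\geq-B\eta\,g(s)$.

Let $\mu_1\leq\dots\leq\mu_n$ be the eigenvalues of $\nabla^2P_{s,t}b^\eta$. By (\ref{eq:Lich}) and $\sec\geq0$, wherever $\mu_1<0$ we have, in the barrier sense,
\[
(\partial_t-\Delta)\mu_1\geq2\sum_{l\geq2}R_{1l1l}\,\mu_l\geq2\Ric_{11}\mu_1\geq\frac Ct\,\mu_1~.
\]
Hence $\mu_1\geq-(t/s)^CB\eta$. Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid} (1)]
If $M$ is compact, take $\Psi^g=0$ and $\Psi^h=0$. Otherwise fix $p\in M$, and for $s\in[0,T]$ consider the function of Cheeger and Gromoll \cite{CG}:
\[
b_s(x):=\limsup_{y\to\infty}\,\big[d_s(p,y)-d_s(x,y)\big]~.
\]
It is $1$-Lipschitz for $d_s$, and $|b_s-b_0|\leq C\sqrt s$ by (\ref{eq:dist}).

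For $s>0$ it is convex, because $\nabla^2d_s(\cdot,y)\leq g(s)/d_s(\cdot,y)$ in the barrier sense. Its sublevel sets are compact. Indeed, if $\{b_s\leq r\}$ were noncompact for some $r\geq0$, then being closed and totally convex it would contain a ray $\gamma$ from $p$. But $b_s(\gamma(\tau))\geq\tau$ along such a ray.

By (\ref{eq:grad}), (\ref{eq:hess}) and Lemma \ref{lem:convex}, $P_{s,t}b_s$ is convex, $1$-Lipschitz and within $C\sqrt t$ of $b_0$. Parabolic regularity lets us pass to a smooth limit $\Psi^g$ along a sequence $s\to0$. It has the same properties. Its sublevel sets are compact since $|\Psi^g_t-b_t|\leq C\sqrt t$.

Construct $\Psi^h$ in the same way, with base point $\iota(p)$. The function $b_0$ depends only on the pointed initial space, so $|\Psi^g_t-\Psi^h_t\circ\iota|\leq C\sqrt t$.
\end{proof}

\subsection{Comparing sublevel sets}

\begin{proof}[Proof of Theorem \ref{thm:rigid} (2)]
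Put $w:=\Psi^h_t\circ F_t-\Psi^g_t$. Then $|w|\leq(A+C)\sqrt t$. In the notation of Subsection \ref{sub:preserve}, the chain rule and (\ref{eq:HM}) give
\[
(\partial_t-\Delta)w=\sum_i(1-\lambda_i)\,\nabla^2\Psi^h(\tilde e_i,\tilde e_i)\geq0~,
\]
because $F_t$ is a contraction and $\Psi^h_t$ is convex. Applying the maximum principle from time $s$ and letting $s\to0$, we obtain $w\geq0$.

Fix $t$, and consider the compact sets $\Omega_r^g:=\{\Psi_t^g\leq r\}$ and $\Omega_r^h:=\{\Psi_t^h\leq r\}$. Since $w\geq0$, we have $F_t^{-1}(\Omega^h_r)\subset\Omega^g_r$. By Lemma \ref{lem:onto}, $F_t$ is onto. So $F_t(\Omega_r^g)\supset\Omega_r^h$, and the area formula gives
\begin{equation}\label{eq:vol}
\vol_{h(t)}\Omega^h_r\;\leq\;\int_{\Omega^g_r}\Jac F_t\;d\!\vol_{g(t)}\;\leq\;\vol_{g(t)}\Omega^g_r~.
\end{equation}

Now apply Theorem \ref{thm:contract} to $\iota^{-1}$, and repeat the argument for the resulting solution with the same two functions $\Psi^g,\Psi^h$. We get $\vol_{g(t)}\Omega_r^g\leq\vol_{h(t)}\Omega_r^h$. Thus equality holds throughout (\ref{eq:vol}), for every $r$, and so $\Jac F_t\equiv1$. Since all $\lambda_i\leq1$, this means $F_t^*h(t)=g(t)$. Lemma \ref{lem:onto} completes the proof.
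\end{proof}

\section{Removing the sign assumption}\label{sec:sign}

We now prove Theorem \ref{thm:unique}. Let $F$ be the solution constructed in Section \ref{sec:contract}. Since $1\leq\phi(s)/s\leq e^{as}$, (\ref{eq:metric}) gives
\begin{equation}\label{eq:upper}
F_s^*h(s)\leq(1+C\kappa s)\,g(s)~.
\end{equation}
By Shi's estimates, (\ref{eq:Fder}) also holds at time $s$ with $h(s)$ as the target metric. We show that $F_s$ is close to an isometry in two senses: uniformly but without a rate, and on average with a rate.

\subsection{Uniform closeness}

\begin{lem}\label{lem:blow}
The quantity $\eps(s):=\sup_M|F_s^*h(s)-g(s)|$ tends to $0$ as $s\to0$.
\end{lem}

\begin{proof}
Suppose instead that $|F_{s_j}^*h(s_j)-g(s_j)|(x_j)\geq\eps>0$ with $s_j\to0$. Rescale both flows parabolically so that $s_j$ becomes time $1$, with base points $x_j$ and $\iota(x_j)$. By Hamilton's compactness theorem \cite{Ham}, a subsequence converges smoothly to a pair of $(K,0)$-flows $(\hat M,\hat g(t))$ and $(\hat N,\hat h(t))$, defined for all $t>0$.

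By (\ref{eq:Fder}) and the bound on $d_t^h(F_t,\iota)$, we may assume that the rescaled maps converge smoothly to a map $\hat F$. The rescaled changes of time tend to the identity. So $\hat F$ solves (\ref{eq:HM}) with $\phi(t)=t$, and
\[
\hat F_t^*\hat h(t)\leq\hat g(t)~,\qquad|\partial_t\hat F|\leq C/\sqrt t~.
\]
By the choice of $x_j$, $\hat F_1$ is not a local isometry.

It remains to identify the initial value of $\hat F$. The maps $F_t$ are onto, and by (\ref{eq:dist}),
\[
\big|d^h_t(F_t(x),F_t(y))-d_t^g(x,y)\big|\leq C\sqrt t+C\kappa t\,d_t^g(x,y)~.
\]
Hence $\hat F_t$ is onto and changes distances by at most $C\sqrt t$. The bound on $\partial_t\hat F$ and (\ref{eq:metric}) show that $\hat F_t$ converges as $t\to0$ to a map $\hat\iota$, with $d_t^{\hat h}(\hat F_t,\hat\iota)\leq C\sqrt t$. Letting $t\to0$ and using (\ref{eq:dist}), we see that $\hat\iota$ preserves the initial distances and has dense image. By completeness it is an isometry of the initial spaces.

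Theorem \ref{thm:rigid}, with $T=4$, now says that $\hat F_1$ is an isometry. This is a contradiction.
\end{proof}

\subsection{Closeness on average}

Given $x_1\in M$ and $t_1\leq T$, define the time-independent weight
\[
\omega(x):=\exp\big(-d^g_{t_1}(x_1,x)/\sqrt{t_1}\big)~.
\]
We have $(n-1)\sqrt\kappa\leq1/(2\sqrt{t_1})$. So (\ref{eq:dist}), (\ref{eq:metric}) and volume comparison give, for $t\leq t_1$:
\begin{equation}\label{eq:weight}
|\nabla\omega|_{g(t)}\leq\frac{C\omega}{\sqrt{t_1}}~,\qquad\int\omega\,d\!\vol_{g(t)}\leq Ct_1^{n/2}~.
\end{equation}

\begin{lem}\label{lem:average}
For $s\leq\min(t_1,T/4)$,
\[
\int|F_s^*h(s)-g(s)|\,\omega\,d\!\vol_{g(s)}\leq C\sqrt{s/t_1}\;t_1^{n/2}~.
\]
\end{lem}

\begin{proof}
Compute volumes and Jacobians using $g(s)$ and $h(s)$, and put $J:=\Jac F_s$. By (\ref{eq:upper}) all eigenvalues of $F_s^*h(s)$ lie in $[0,1+C\kappa s]$. Therefore, with a further constant $C'=C'(n,K)$,
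\[
|F_s^*h(s)-g(s)|\leq C(1-J)+C'\kappa s~.
\]
Let $F'$ be the solution which Theorem \ref{thm:contract} associates with $\iota^{-1}$. Both $F_s$ and $F_s'$ are onto, and $\Jac F'_s\leq1+C\kappa s$. Moreover $F_s'\circ F_s$ moves points by at most $C\sqrt s$ in $d^g_{t_1}$. Using the area formula twice:
\begin{align*}
\int_M\omega&\leq(1+C\kappa s)\int_N\omega\circ F_s'\leq(1+C\kappa s)\int_M(\omega\circ F_s'\circ F_s)\,J\\
&\leq(1+C\kappa s)\,e^{C\sqrt{s/t_1}}\int_M\omega J~.
\end{align*}
Since $\kappa s\leq\sqrt{s/t_1}$, it follows that $\int(1-J)\,\omega\leq C\sqrt{s/t_1}\int\omega$. Now use (\ref{eq:weight}).
\end{proof}

\subsection{Restarting the flow}

For small $s$, let $G$ solve (\ref{eq:HM}) with $\phi(t)=t$ and $G_s=F_s$, and put
\[
k:=G_t^*h(t)-g(t)~.
\]
The next estimate rests on the fact that the reaction term for $|k|$ is the scalar curvature with coefficient one, which cancels against the decay of the volume form. This mechanism appears in \cite{AC,BCW}, and integral estimates exploiting it for the Ricci--DeTurck flow were developed in \cite{DSS}.

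\begin{lem}\label{lem:decay}
There are $\eps_0\in(0,1/2)$ and $\gamma>0$, depending only on $n,K$, such that if $|k|\leq\eps_0$ on $M\times[s,t_1]$, then
\[
\sup_M|k(t_1)|\leq\min\big\{(t_1/s)^C\eps(s)\,,\;C(s/t_1)^\gamma\big\}~.
\]
\end{lem}

\begin{proof}
By (\ref{eq:Fder}) and the comment after (\ref{eq:Bern}), $|\nabla^mk|\leq C_mt^{-m/2}$, with constants independent of $s$ and $\eps_0$. Interpolating with $|k|\leq\eps_0$ gives
\[
\sqrt t\,|\nabla k|+t\,|\nabla^2k|\leq C\sqrt{\eps_0}~.
\]
Let $R$ and $\tilde R$ be the scalar curvatures of $g$ and of $G^*h=g+k$. Then $|\tilde R-R|\leq C\sqrt{\eps_0}/t$. Also $|\nabla dG|\leq C|\nabla k|$, since $\nabla dG$ is the image under $dG$ of the difference of their Levi-Civita connections.

The eigenvalues of $k$ are $k_i=\lambda_i-1$. By (\ref{eq:Bochner}),
\[
(\partial_t-\Delta)|k|^2\leq-2(1-C\eps_0)|\nabla k|^2+4\sum_{i\neq l}S_{il}k_ik_l+\frac{C\eps_0}t|k|^2~.
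\]
Since $S_{il}+\kappa\geq0$ and $2k_ik_l\leq|k|^2$ for $i\neq l$, the middle term is at most $(2\tilde R+C\kappa)|k|^2$. Hence
\begin{equation}\label{eq:k2}
(\partial_t-\Delta)|k|^2\leq-2(1-C\eps_0)|\nabla k|^2+2\Big(R+C\kappa+\frac{C\sqrt{\eps_0}}t\Big)|k|^2~,
\end{equation}
and we may assume that the last bracket is non-negative. It is at most $C/t$, so for small $\eps_0$ the maximum principle gives the first bound.

For the second bound let $p\in(1,2)$ and $\eta>0$, and put $q:=|k|^2+\eta$ and $\zeta:=q^{p/2}$. From (\ref{eq:k2}) and $|\nabla q|^2\leq4q|\nabla k|^2$ we obtain
\[
(\partial_t-\Delta)\zeta\leq-p(p-1-C\eps_0)\,q^{p/2-1}|\nabla k|^2+p\Big(R+C\kappa+\frac{C\sqrt{\eps_0}}t\Big)\zeta~.
\]
Fix $p=p(n,K)$ so close to $1$ that $(p-1)R\leq1/(8t)$. Then fix $\eps_0$ so small that $C\eps_0\leq(p-1)/2$ and $pC\sqrt{\eps_0}\leq1/8$. Since $|\nabla\zeta|^2\leq p^2\zeta\,q^{p/2-1}|\nabla k|^2$, we arrive at
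\[
(\partial_t-\Delta)\zeta\leq-c\,\frac{|\nabla\zeta|^2}\zeta+\Big(R+C\kappa+\frac1{4t}\Big)\zeta~.
\]

Multiply by $\omega$ and integrate by parts. This is justified because $\zeta$ and its derivatives are bounded and (\ref{eq:weight}) holds. The term $R\zeta$ cancels against $\partial_t\,d\!\vol=-R\,d\!\vol$. The cross term satisfies
\[
|\nabla\zeta||\nabla\omega|\leq c\,\frac{|\nabla\zeta|^2}\zeta\,\omega+\frac C{t_1}\zeta\omega~.
\]
As $\kappa\leq1/t_1$, we obtain
\[
\frac d{dt}\int\zeta\omega\,d\!\vol_{g(t)}\leq\Big(\frac1{4t}+\frac C{t_1}\Big)\int\zeta\omega\,d\!\vol_{g(t)}~.
\]
Integrate over $[s,t_1]$ and let $\eta\to0$. Using $|k|^p\leq|k|$ and Lemma \ref{lem:average}:
\[
\int|k(t_1)|^p\,\omega\,d\!\vol_{g(t_1)}\leq C\Big(\frac{t_1}s\Big)^{1/4}\Big(\frac s{t_1}\Big)^{1/2}t_1^{n/2}=C\Big(\frac s{t_1}\Big)^{1/4}t_1^{n/2}~.
\]

Finally, let $m:=|k(x_1,t_1)|\leq1$. Since $|\nabla k|\leq C/\sqrt{t_1}$, we have $|k|\geq m/2$ on the ball of radius $cm\sqrt{t_1}$ around $x_1$. By (\ref{eq:class}) this ball has volume at least $cm^nt_1^{n/2}$, and $\omega\geq c$ on it. Thus $m^{n+2}\leq C(s/t_1)^{1/4}$. As $x_1$ is arbitrary, the second bound holds with $\gamma=1/(4n+8)$.
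\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Complete Ricci flows of bounded curvature are determined by their smooth initial metric \cite{CZ}. It is therefore enough to treat a short time interval, and our assumption $\kappa T\leq1/(4n^2)$ is no restriction.

With the constants of Lemma \ref{lem:decay}, choose $B\geq1$ such that $CB^{-\gamma}\leq\eps_0/2$. By Lemma \ref{lem:blow}, $B^C\eps(s)\leq\eps_0/2$ for all small $s$. As long as $|k|\leq\eps_0$, Lemma \ref{lem:decay} then gives $|k|\leq\eps_0/2$: use the first bound for $t\leq Bs$ and the second for $t\geq Bs$. By continuity, $G$ exists on $[s,T]$ and
\[
|G_t^*h(t)-g(t)|\leq C(s/t)^\gamma~.
\]
Moreover $d_t^h(G_t,\iota)\leq C\sqrt t$, by (\ref{eq:move}).

Let $s\to0$. By (\ref{eq:Bern}), a subsequence of these solutions converges to a solution on $(0,T]$ consisting of local isometries, at distance at most $C\sqrt t$ from $\iota$. By Lemma \ref{lem:onto} it equals $\iota$. So the bijection $\iota$ is smooth, and $\iota^*h(t)=g(t)$.
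\end{proof}

\section{Applications}\label{sec:apps}

Let $\mathcal M(n,v)$ be the class of complete connected Riemannian $n$-manifolds with complex sectional curvature at least $-1$, all of whose unit balls have volume at least $v$.

By \cite[Theorems 2 and 6]{BCW}, every member of $\mathcal M(n,v)$ is the initial metric of a complete Ricci flow on $[0,\tau]$ with $|\Rm|\leq K/t$ and complex sectional curvature at least $-K$. Here $\tau,K>0$ depend only on $n,v$. Under these bounds, unit balls keep a volume of at least $v'(n,v)>0$ for a time depending only on $n,v$ \cite[Lemma 2.3]{ST1}. The Bishop--Gromov inequality and \cite{CGT} then bound the injectivity radius below by a multiple of $\sqrt t$. After adjusting $K$ and $\tau$, these flows are therefore $(K,K)$-flows on $(0,\tau]$.

\begin{cor}\label{cor:limit}
Let $(M_i,g_i,p_i)$, with $(M_i,g_i)\in\mathcal M(n,v)$, converge to $(X,d,p)$ in the pointed Gromov--Hausdorff sense. Then $X$ carries exactly one smooth structure together with a $(K,K)$-flow on $(0,\tau]$ whose initial distance is $d$. The entire sequence of flows $(M_i,g_i(t),p_i)$ converges to this flow in the smooth pointed sense.
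\end{cor}

\begin{proof}
By \cite{Ham}, every subsequence has a further subsequence converging smoothly on $(0,\tau]$ to a $(K,K)$-flow. The estimate (\ref{eq:dist}) holds uniformly in $i$, so the pointed initial space of the limit is isometric to $(X,d,p)$. By Theorem \ref{thm:unique}, all such flows coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose that the assertion fails for pairs $M_i,M_i'$ whose Gromov--Hausdorff distances tend to $0$. By the Bishop--Gromov inequality they all lie in $\mathcal M(n,\tilde v)$, for some $\tilde v=\tilde v(n,v,D)$. After passing to a subsequence, both sequences converge to one compact space $X$.

Let $(X,g(t))$ be the flow of Corollary \ref{cor:limit}. Since $X$ is compact, for large $i$ there are diffeomorphisms $\psi_i:X\to M_i$ and $\psi_i':X\to M_i'$ such that $\psi_i^*g_i(t)$ and $(\psi'_i)^*g_i'(t)$ both converge to $g(t)$, for each $t\in(0,\tau]$.

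By (\ref{eq:dist}), for each fixed $t$ the diffeomorphism $\psi_i'\circ\psi_i^{-1}$ changes the original distances by at most $C(\sqrt t+tD)+o(1)$ as $i\to\infty$, where $C=C(n,v,D)$. This is less than $\eps$ if $t$ is small and $i$ is large, a contradiction.
\end{proof}

Taking the two flows in Theorem \ref{thm:unique} to be the same, we obtain:

\begin{cor}
Every isometry of the initial space of a $(K,\kappa)$-flow is smooth and preserves each $g(t)$. In particular, every space $X$ as in Corollary \ref{cor:limit} is a limit of smooth metrics on $X$ which are invariant under its full isometry group and have complex sectional curvature uniformly bounded below.
\end{cor}

Our last application concerns cones. Schulze and Simon \cite{SS} showed that the asymptotic cone of a manifold with bounded non-negative curvature operator and Euclidean volume growth is the initial space of some expanding soliton. By the following statement, there is no other way to flow out of such a cone within our class.

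\begin{cor}
A metric cone is the initial space of at most one $(K,0)$-flow on $(0,T]$. If there is one, then the dilations $\delta_r$ of the cone are smooth, and
\[
\delta_r^*\,g(r^2t)=r^2g(t)\qquad\text{whenever }t,\,r^2t\in(0,T]~.
\]
\end{cor}

\begin{proof}
The first claim is Theorem \ref{thm:unique}. For the second, $h(t):=r^{-2}g(r^2t)$ is a $(K,0)$-flow with initial distance $d_0/r$, and $\delta_r$ is an isometry from $d_0$ to $d_0/r$. Apply Theorem \ref{thm:unique} with $\iota=\delta_r$.
\end{proof}

\end{document}
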